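\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{fullpage}
\usepackage[colorlinks=true,allcolors=black]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}{Remark}[section]
\numberwithin{equation}{section}
\allowdisplaybreaks

\newcommand{\p}{\partial}
\newcommand{\e}{\varepsilon}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\al}{\alpha}
\newcommand{\f}{\frac}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\bx}{\mathbf{x}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cY}{\mathcal{Y}}
\newcommand{\cZ}{\mathcal{Z}}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}

\keywords{Water waves, surface tension, corner, self-similar solution, Dirichlet--Neumann operator}
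\subjclass[2020]{35R35, 35Q35, 35C06, 76B45}

\begin{document}

\title{Self-Similar Two-Dimensional Capillary Water Waves with an Initial Corner}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study a wedge of ideal fluid that is released from rest and moves under surface tension alone. In 1983 Keller and Miksis predicted that the motion is self-similar, with length scale $t^{2/3}$, and computed it numerically. We prove that such a solution exists whenever the opening angle is close to $\pi$. The corner is rounded off instantly and emits a train of capillary waves, whose asymptotics we determine. The phase contains a logarithmic correction, and the curvature is unbounded at infinity. Reversing time gives a smooth water wave of small slope that forms a corner in finite time.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}\label{s:Intro}

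When a liquid sheet breaks, or two bodies of liquid touch, the free surface is left with a sharp edge, and surface tension sets the fluid in motion. The basic inviscid model of this process is a two-dimensional wedge of fluid that is initially at rest. We call it the \textbf{Keller--Miksis problem}.

The problem has no intrinsic length. Keller \& Miksis \cite{KM} deduced that the flow should be self-similar, with lengths proportional to $t^{2/3}$. They computed the profile numerically and found capillary waves on it. Their solution has become a standard model for recoil and coalescence. For linearized, asymptotic and numerical studies, see Lawrie \cite{La}, Keller, Milewski \& Vanden-Broeck \cite{KMV}, and Sierou \& Lister \cite{SL}. To our knowledge, its existence has not been proved for any opening angle other than $\pi$.

The Cauchy theory of water waves with surface tension does not reach such data. The low-regularity results of Alazard, Burq \& Zuily \cite{ABZ}, Nguyen \cite{Ng} and Wan \cite{Wan} all require a surface with H\"older continuous normal. Without surface tension, solutions with angled crests were constructed by Wu \cite{Wu} and by C\'ordoba, Enciso \& Grubic \cite{CEG}. Agrawal \cite{Ag} introduced an energy adapted to angled crests in the presence of surface tension, but it admits corners only when the surface tension vanishes.

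More is known when Euler's equations are replaced by Darcy's law, which makes the interface equation parabolic. Garc\'ia-Ju\'arez, G\'omez-Serrano, Nguyen \& Pausader \cite{GGNP} constructed self-similar solutions of the gravity Muskat problem from corners of small slope. Agrawal \& Patel \cite{AP} did so for the Hele-Shaw problem with surface tension and opening angle close to $\pi$. Wan \& Yang \cite{WY2} treated small cones in the three-dimensional Muskat problem with surface tension. In this paper we treat the Euler equations, where the interface equation is dispersive and quasilinear.

Let the fluid occupy $\Omega_t=\{(x,y)\in\R^2: y<\eta(t,x)\}$, with free surface $\Sigma_t$ and upward unit normal $n$. We neglect gravity, and normalize the density and the surface tension to one. The velocity potential $\phi$ satisfies
\begin{equation}\label{WW}
\begin{cases}
\Delta\phi=0 & \text{in }\Omega_t,\\
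\p_t\eta=\sqrt{1+\eta_x^2}\,\p_n\phi & \text{on }\Sigma_t,\\
\p_t\phi+\f12|\nabla\phi|^2=\kappa & \text{on }\Sigma_t,
\end{cases}
\qquad \kappa=\f{\eta_{xx}}{(1+\eta_x^2)^{3/2}}.
\end{equation}
The initial state is a wedge of opening angle $\pi+2\e$ at rest:
\begin{equation}\label{Data}
\eta(0,x)=\eta_0(x):=|x|\tan\e,\qquad \nabla\phi(0,\cdot)=0.
\end{equation}

\subsection{Formulation of the Keller--Miksis problem}
The second equation of \eqref{WW} says that $\p_t\eta$ is the Dirichlet--Neumann operator $G(\eta)$ applied to the trace of $\phi$. Since $G(0)=|D|$, the linearization at the flat state is
\begin{equation}\label{Lin}
\p_t^2\eta+|D|^3\eta=0.
\end{equation}
The system \eqref{WW} is invariant under $\eta\mapsto\lambda^{-1}\eta(\lambda^{3/2}t,\lambda x)$, with the corresponding scaling of $\phi$. The data \eqref{Data} are invariant too, and $\eta_0$ just fails to belong locally to the critical space $H^{3/2}$. We therefore look for a solution of the form
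\begin{equation}\label{SS}
\eta(t,x)=t^{\f23}\eta_*(t^{-\f23}x),\qquad \phi(t,X)=t^{\f13}\phi_*(t^{-\f23}X),\qquad X=(x,y).
\end{equation}
Put $\Omega=\{y<\eta_*(x)\}$ and $\Sigma=\p\Omega$. By substitution, \eqref{SS} solves \eqref{WW} for $t>0$ if and only if
\begin{equation}\label{Profile}
\begin{cases}
\Delta\phi_*=0 & \text{in }\Omega,\\
\p_n\phi_*=\f23X\cdot n & \text{on }\Sigma,\\
\f13\phi_*-\f23X\cdot\nabla\phi_*+\f12|\nabla\phi_*|^2=\kappa & \text{on }\Sigma.
\end{cases}
\end{equation}

\subsection{Main results}
We write $\la x\ra=(1+|x|^2)^{1/2}$. The first result is the existence of the Keller--Miksis solution for both convex and reentrant wedges that are nearly flat.

\begin{theorem}\label{t:Exist}
There exist $\e_0>0$ and $C>0$ such that, for $|\e|<\e_0$, the problem \eqref{Profile} has a solution with $\eta_*\in C^\infty(\R)$ and $\phi_*\in C^\infty(\overline\Omega)$, both even in $x$, which satisfies
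\begin{align}
&\la x\ra^{\f74}|\eta_*(x)-\eta_0(x)|+\la x\ra^{\f32}|\eta_*'(x)-\eta_0'(x)|\le C|\e|\qquad (x\ne0),\label{EtaBound}\\
&\|\phi_*\|_{L^\infty(\Omega)}+\|\la X\ra^{\f12}\nabla\phi_*\|_{L^\infty(\Omega)}+\|\nabla\phi_*\|_{L^2(\Omega)}\le C|\e|.\label{PhiBound}
\end{align}
The pair \eqref{SS} is a smooth solution of \eqref{WW} for all $t>0$. It attains the data \eqref{Data} in the energy norm,
\begin{equation}\label{Attain}
\|\eta(t)-\eta_0\|_{H^1(\R)}+\|\nabla\phi(t)\|_{L^2(\Omega_t)}\le C|\e|\,t^{\f13},\qquad 0<t\le1,
\end{equation}
and it conserves energy:
\begin{equation}\label{Energy}
\f12\int_{\Omega_t}|\nabla\phi|^2\,dX+\lim_{R\to\infty}\big(\operatorname{length}(\Sigma_t\cap B_R)-2R\big)=0.
\end{equation}
\end{theorem}

The second result describes the emitted waves and the tip. Let $\theta=\arctan\eta_*'$ be the inclination of $\Sigma$.

\begin{theorem}\label{t:Asymp}
There are real analytic functions $a=\f{3}{\sqrt\pi}\e+O(\e^2)$ and $b=\f\pi4+O(\e)$ of $\e$ with the following property. At the point of $\Sigma\cap\{x>0\}$ at distance $\rho\ge2$ from the origin,
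\begin{align*}
\theta&=\e+a\rho^{-\f32}\sin\Big(\f4{27}\rho^3+\f{a^2}{18}\log\rho-b\Big)+O\big(|\e|\rho^{-\f74}\big),\\
\kappa&=\f49a\rho^{\f12}\cos\Big(\f4{27}\rho^3+\f{a^2}{18}\log\rho-b\Big)+O\big(|\e|\rho^{\f14}\big).
\end{align*}
The height and the curvature of the tip are real analytic in $\e$, and
\[
\eta_*(0)=\f{\Gamma(1/3)}{\pi}\e+O(\e^2),\qquad \eta_*''(0)=\f{2\Gamma(2/3)}{3\pi}\e+O(\e^2).
\]
\end{theorem}

The system \eqref{WW} is invariant under $(t,\phi)\mapsto(-t,-\phi)$. After decreasing $\e_0$, the two theorems therefore give the following.

\begin{corollary}\label{t:Corner}
For $0<|\e|<\e_0$, the system \eqref{WW} has a smooth solution on $-\infty<t<0$ with slope at most $C|\e|$, and with bounded velocity and finite kinetic energy at each time, that forms a corner at $t=0$. At the surface point with $x=0$, the curvature and the speed are nonzero multiples of $|t|^{-2/3}$ and $|t|^{-1/3}$, respectively.
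\end{corollary}

\begin{remark}
i) As far as we know, these are the first solutions of the water wave system with surface tension whose initial free surface has a corner. Restricted to $x>0$, they also describe a wedge of angle $\f\pi2+\e$ against a vertical wall, with contact angle $\f\pi2$ for $t>0$.

ii) The curvature is unbounded at spatial infinity at every time. Thus Corollary \ref{t:Corner} is not a blow-up result for the Sobolev classes of \cite{ABZ}. The corner forms by the focusing of short waves, as in the dispersive blow-up of Bona \& Saut \cite{BS}. The surface remains a graph, in contrast with the splash singularities of \cite{CCFGG}.

iii) We do not treat angles far from $\pi$, or the stability of the solution. Uniqueness is obtained only within the class of Proposition \ref{t:IFT}.
\end{remark}

Our strategy resembles, in outline, the small-data theory of Wan \& Yang \cite{WY1} for the Hele-Shaw flow with an elastic interface, which builds on Nguyen \& Pausader \cite{NP} and Nguyen \cite{Ng2}. One splits the Dirichlet--Neumann operator as $|D|$ plus a remainder and composes $|D|$ with the principal part of the surface force. One then inverts the resulting linear equation and treats the rest by a fixed-point argument.

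In \cite{WY1} the remainders are absorbed by parabolic smoothing, which is not available here. At $t=1$, the slope of the solution of \eqref{Lin} with data \eqref{Data} oscillates with amplitude $x^{-3/2}$ and frequency $\f49x^2$. To be integrable along this wave train, an error must be smaller than the principal terms by more than a factor $x^{-3}$. The quadratic terms are smaller only by $x^{-3/2}$, and the cubic terms are exactly at the threshold. Three ingredients deal with this.

The first is the choice of parameter on the surface. We use the potential of the velocity relative to the expanding frame, which is the self-similar analogue of the hodograph variable for steady waves. In this parameter the remainder of the Dirichlet--Neumann operator lies below the threshold.

The second is a holomorphic change of unknown, borrowed from Crapper's explicit steady capillary waves \cite{Cr}. It removes the leading quadratic terms and the nonresonant cubic terms by an algebraic identity.

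The third concerns the resonant cubic term, which is a real frequency shift of size $1/x$. We absorb it into the parametrization, as in the classical method of strained coordinates. All solutions then oscillate with the same phase, and the implicit function theorem applies in fixed Banach spaces. Logarithmic phase corrections of this kind are known for small smooth capillary waves \cite{IT,IP}, and for self-similar solutions of the binormal flow \cite{GRV} and of the modified KdV equation \cite{CCV}.

In Section \ref{s:Reduct} we reduce \eqref{Profile} to an equation $\cF(m,g,\ell)=0$. In Section \ref{s:Nonlinear} we estimate $\cF$ and solve this equation. Section \ref{s:Proof} contains the proofs of the two theorems. The linear estimates are proved in Appendix \ref{s:Linear}, and the estimates for the Dirichlet--Neumann operator in Appendix \ref{s:DN}.

\section{Reduction of the profile equations}\label{s:Reduct}

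We identify $\R^2$ with $\C$. Let $Z(s)$, $s\in\R$, parametrize $\Sigma$ from left to right, and write
\[
Z'=\sigma e^{i\theta},\qquad Z=(p+iq)e^{i\theta},\qquad \psi=\phi_*\circ Z,\qquad v=\psi'/\sigma,\qquad N=\sigma\,\p_n\phi_*.
\]
The first two relations are compatible exactly when
\begin{equation}\label{Frame}
p'=\sigma+q\theta',\qquad q'=-p\theta'.
\end{equation}
Since $X\cdot n=q$ and $\kappa=\theta'/\sigma$, the boundary conditions in \eqref{Profile} become
\begin{align}
N&=\tfrac23\sigma q,\label{Kin}\\
\theta'&=\sigma\big(\tfrac13\psi-\tfrac23pv+\tfrac12v^2-\tfrac29q^2\big).\label{Dyn}
\end{align}

Let $H$ be the Hilbert transform, with symbol $-i\operatorname{sgn}\xi$. For an odd function $\ell$, define $\al$ by $\al(0)=0$ and $\al'(s)=\exp\int_0^s\ell$, and put
\begin{equation}\label{Gl}
G_\ell u(s)=\f1\pi\,\mathrm{p.v.}\!\int_\R\f{\al'(s)\,u'(y)}{\al(s)-\al(y)}\,dy=:|D|u(s)+\cR_\ell u(s).
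\end{equation}
The integral is improper at infinity. For real $\ell$ and bounded $u\in H^1_{loc}$,
\begin{equation}\label{GlH}
G_\ell u=\p_s\big[H(u\circ\al^{-1})\circ\al\big],
\end{equation}
where $H$ is defined modulo constants. For the part of $u$ near $s$ this is a change of variables. For the rest, one differentiates under the integral and integrates by parts.

Suppose that $Z\circ\al^{-1}$ is the boundary value of a conformal map from the lower half-plane $\C_-$ onto $\Omega$. Then $G_\ell$ is the Dirichlet--Neumann operator in the parameter $s$, and $\log(\sigma/\al')+i\theta$ is the boundary value of a holomorphic function. This leads to
\begin{equation}\label{Conf}
N=G_\ell\psi,\qquad \ell-\sigma'/\sigma+G_\ell\theta=0.
\end{equation}
We shall solve \eqref{Frame}--\eqref{Dyn} and \eqref{Conf} with $p,\theta,\ell$ odd and $q,\sigma,\psi,N$ even. In Section \ref{s:Proof} we check that this yields a solution of \eqref{Profile}.

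\subsection{Function spaces and linear estimates}
We write $f=O(s^{-\beta})$ if $|f|\lesssim\la s\ra^{-\beta}$. We write $f=O_2(s^{-\beta})$ if
\[
\|f\|_\beta:=\sup_{R\ge1}R^{\beta-\f12}\|f\|_{L^2(R\le\la s\ra\le2R)}\lesssim1.
\]
The same notation is used on $[1,\infty)$. The following rules will be used freely.
\begin{itemize}
\item A function that is $O(s^{-\beta})$ is $O_2(s^{-\beta})$, and $O(s^{-\beta_1})\,O_2(s^{-\beta_2})=O_2(s^{-\beta_1-\beta_2})$.
\item If $f=O_2(s^{-\beta})$ with $\beta>1$, then $\int_s^\infty|f|=O(s^{1-\beta})$ for $s\ge0$.
\item If $f$ and $f'$ are $O_2(s^{-\beta})$, then $f=O(s^{\f12-\beta})$.
\end{itemize}
Our spaces are
\[
\cY=\{g\text{ real and odd}:\|g\|_{7/4}<\infty\},\qquad
\cZ=\Big\{\ell=\f{cs}{1+s^2}+\ell_1:\ c\in\R,\ \ell_1\in\cY\Big\},
\]
with $\|\ell\|_\cZ=|c|+\|\ell_1\|_{7/4}$. We also set
\[
\omega(s)=\f4{27}s^3,\qquad L=\p_s^2+i\omega'\p_s-\f29is,\qquad h(s)=\f{1-(1+is)^{-3}}{s}.
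\]
The function $h$ is bounded and holomorphic in $\C_-$, and $h(-s)=-\overline{h(s)}$ on $\R$. For $s\ge1$ we have $h=s^{-1}+O(s^{-4})$, and this expansion can be differentiated.

At the flat state, \eqref{Frame}--\eqref{Dyn} linearize to $\Im L\Psi=0$, where $\Psi=\psi-iH\psi$. The next two propositions are proved in the appendices.

\begin{proposition}\label{t:Linear}
There is a linear map $(m,g)\mapsto(\Psi,A)$ from $\R\times\cY$ to $H^2_{loc}(\R)\times\C$ such that
\[
\Psi(-s)=\overline{\Psi(s)},\qquad \operatorname{supp}\widehat\Psi\subset(-\infty,0],\qquad \Im L\Psi=g.
\]
If $|m|+\|g\|_{7/4}\le1$, then $|A|\lesssim1$ and
\begin{align}
&\Psi=O(s^{-1}),\qquad \Re\Psi=O(s^{-\f52}),\qquad \Psi'=O(s^{-\f12}),\label{PsiOne}\\
&\Psi''+i\omega'\Psi'=-\f{8m}{9\pi}+O_2(s^{-\f32}),\label{PsiTwo}\\
&\Psi'=As^{-\f12}e^{-i\omega}+O(s^{-\f34})\qquad(s\ge1).\label{PsiThree}
\end{align}
For $(m,g)=(1,0)$, the pair $(\Psi,A)$ is
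\begin{equation}\label{PsiZero}
\Psi_0(s)=\f2\pi\int_0^\infty e^{-is\xi}\,\f{\sin\xi^{3/2}}{\xi^{3/2}}\,d\xi,\qquad A_0=-\f2{\sqrt\pi}e^{i\pi/4}.
\end{equation}
\end{proposition}

\begin{proposition}\label{t:DN}
The following bounds hold uniformly for $\ell$ in a small ball of the complexification of $\cZ$.

$(i)$ If $u=O(s^{-3/2})$ and $u'=O_2(s^{1/2})$, then $\cR_\ell u=O_2(s^{-7/4})$.

$(ii)$ If in addition $u'=O(s^{-1/2})$ and $u''=O_2(s^{3/2})$, then $(\cR_\ell u)'=O_2(s^{-7/4})$.

$(iii)$ If $u$ is odd and $u'=O_2(s^{-2})$, then $\|G_\ell u\|_\cZ\lesssim1$.
\end{proposition}

Since $\al$ is odd, $G_\ell$ and $\cR_\ell$ preserve parity.

\subsection{The potential}
Our unknown is $\bx=(m,g,\ell)$ in a small ball of $\R\times\cY\times\cZ$. With $\Psi$ from Proposition \ref{t:Linear}, define
\begin{equation}\label{Defw}
w=\f38h\Psi',\qquad F=\f{\Psi'}{(1-w)^2},\qquad E=2\log\f{1+w}{1-w},
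\end{equation}
and
\begin{equation}\label{Defpsi}
\psi(s)=-\int_s^\infty\Re F,\qquad f=\cR_\ell\psi,\qquad N=G_\ell\psi.
\end{equation}
The function $\Psi'$ is small in $L^\infty$ and has spectrum in $(-\infty,0]$. Hence $\Psi'$ and $w$ extend to small bounded holomorphic functions in $\C_-$, and so do $F$ and $E$. As $F,E\in L^4(\R)$, we get $HF=iF$ and $HE=iE$. Therefore
\begin{equation}\label{Holo}
N=-\Im F+f,\qquad |D|\Im E=\Re E'.
\end{equation}
Moreover $w(-s)=\overline{w(s)}$. Thus $\Re F$ and $\Im E$ are odd, while $\Re E$, $\psi$, $f$ and $N$ are even.

\begin{lemma}\label{t:Potential}
The improper integral in \eqref{Defpsi} converges. With constants $O(\|\bx\|)$, we have
\begin{align}
&w=O(s^{-\f32}),\qquad w'+i\omega'w=O_2(s^{-1}),\qquad w'=O_2(s^{\f12}),\label{wEst}\\
&\psi=\Re\Psi+O(s^{-\f{11}4})=O(s^{-\f52}),\qquad F=\Psi'+O(s^{-2}),\label{psiEst}\\
&f,\,f'=O_2(s^{-\f74}),\qquad f=O(s^{-\f54}).\label{fEst}
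\end{align}
\end{lemma}

\begin{proof}
The bounds \eqref{wEst} follow from \eqref{PsiOne}, \eqref{PsiTwo} and
\begin{equation}\label{wEq}
4(w'+i\omega'w)=\tfrac32h(\Psi''+i\omega'\Psi')+\tfrac32h'\Psi'.
\end{equation}
For $s\ge1$,
\[
F-\Psi'=\f{3}{4s}\Psi'^2+\f{27}{64s^2}\Psi'^3+O(s^{-5}).
\]
By \eqref{PsiThree}, $s^{-2}\Psi'^3=A^3s^{-7/2}e^{-3i\omega}+O(s^{-15/4})$. In the quadratic term we express one factor $\Psi'$ by \eqref{PsiTwo}, and then use \eqref{PsiThree}:
\[
\f{\Psi'^2}{s}=\f{9i}{8s^3}(\Psi'^2)'+\f{2imA}{\pi}s^{-\f72}e^{-i\omega}+O_2(s^{-\f{15}4}).
\]
Integration by parts shows that the integrals over $[s,\infty)$ of $s^{-3}(\Psi'^2)'$ and of the two explicit oscillating terms are $O(s^{-4})$. The other terms contribute $O(s^{-11/4})$. This proves \eqref{psiEst}. Since $\psi'=O(s^{-1/2})$ and $\psi''=\Re F'=O_2(s^{3/2})$, Proposition \ref{t:DN} gives \eqref{fEst}.
\end{proof}

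\subsection{The surface}
We construct the surface separately on $[1,\infty)$ and on $[0,1]$.

\emph{The outer region.} For $s\ge1$, set
\begin{equation}\label{Defr}
\gamma=\f{A\bar A}8,\qquad r=\Big(s^3-\f{27}4\gamma\log s\Big)^{\f13},\qquad k=\f49r^2r'=\omega'-\f\gamma s.
\end{equation}
For $j\le2$, the $j$-th derivative of $r-s$ is $O(|\gamma|s^{-2-j}\log(2s))$. We fix the parametrization by asking that the relative potential $\f13|Z|^2-\psi$ be equal to $\f13r^2$. Together with \eqref{Kin}, this says that $|Z|^2$ and $\bar ZZ'$ should be
\begin{equation}\label{DefM}
Q=r^2+3\psi,\qquad M=rr'+\tfrac32(\psi'-iN)=rr'+\tfrac32(F-if).
\end{equation}
By Lemma \ref{t:Potential}, $Q/s^2$ and $M/s$ are uniformly close to $1$. We define
\begin{equation}\label{Outer}
\sigma=\Big(\f{M\bar M}{Q}\Big)^{\f12},\qquad p-iq=\f M\sigma,\qquad \theta'=\Im\f{M'}M+\f{\Im M}Q.
\end{equation}
Then \eqref{Kin} holds. Since $Q'=2\Re M$, the logarithmic derivative of $p-iq$ is $\bar M/Q+i\theta'$. Hence $(p-iq)'=\sigma+i\theta'(p-iq)$, which is \eqref{Frame}.

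Next, $\sigma(\f23p-v)=\f23rr'$ and $p^2+q^2=Q$. The right-hand side of \eqref{Dyn} therefore equals
\[
\sigma\Big(\f13\psi+\f12\big(v-\tfrac23p\big)^2-\f29Q\Big)=\f{2(rr')^2}{9\sigma}-\f29r^2\sigma-\f13\sigma\psi.
\]
Thus \eqref{Dyn} holds on $[1,\infty)$ if and only if the following function vanishes:
\begin{equation}\label{FOuter}
\cF_1=\f23s\Big(\theta'+k\sinh\tau+\f13\sigma\psi\Big),\qquad \tau=\log\f\sigma{r'}.
\end{equation}

\emph{The inner region.} On $[0,1]$, put $\sigma(s)=\sigma(1)+d(1-s^2)$ with a small constant $d$. Define $\theta'$ by \eqref{Dyn}. Then \eqref{Frame} is an ordinary differential system for $(p,q)$ with continuous coefficients. We solve it backwards from the values at $s=1$ given by \eqref{Outer}.

For $\bx=0$ we find $q=\theta'=0$ and $p(0)=-\f23d$. So for small $\bx$ there is a unique small $d$ with $p(0)=0$. This $d$ and the solution depend analytically on $\psi\in C^1[0,1]$ and on $\sigma(1),p(1),q(1)$. On $[0,1]$ we define
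\begin{equation}\label{FInner}
\cF_1=\big(\tfrac23\sigma q-N\big)'.
\end{equation}

Finally, we extend $q,\sigma,\theta'$ evenly and $p,\cF_1$ oddly, set $\theta=\int_0^s\theta'$, and define
\begin{equation}\label{FTwo}
\cF_2=\ell-\sigma'/\sigma+G_\ell\theta,\qquad \cF=(\cF_1,\cF_2).
\end{equation}
The functions $p,q,\sigma,\theta$ belong to $H^1_{loc}(\R)$.

\begin{lemma}\label{t:Reduction}
If $\cF(\bx)=0$, then \eqref{Frame}, \eqref{Kin}, \eqref{Dyn} and \eqref{Conf} hold on $\R$.
\end{lemma}

\begin{proof}
Only \eqref{Kin} on $[0,1]$ remains to be checked. There $\f23\sigma q-N$ is constant by \eqref{FInner}, and it vanishes at $s=1$.
\end{proof}

\section{Nonlinear estimates and solution of the reduced equation}\label{s:Nonlinear}

The first two terms of \eqref{FOuter} have size $s^{3/2}$. In this section we show that $\cF_1$ is nevertheless $O_2(s^{-7/4})$, and then solve $\cF=0$. All bounds are uniform for $\bx$ in a small ball.

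\subsection{Estimates in the outer region}
\begin{lemma}\label{t:LogM}
Let $\nu=3f/(2rr')$. On $[1,\infty)$ we have $\nu'=O_2(s^{-11/4})$ and
\begin{equation}\label{LogM}
\log\f{M}{rr'}=E-i\nu+\zeta,
\end{equation}
where
\begin{equation}\label{ZetaEst}
\zeta=O(s^{-\f{15}4}),\qquad \zeta'+i\omega'\zeta=O_2(s^{-3}),\qquad \zeta'=O_2(s^{-\f94}).
\end{equation}
\end{lemma}

\begin{proof}
Put $\lambda=(hrr')^{-1}-1$. Then $|\lambda|\le2$. The functions $\lambda,\lambda',\nu,\nu'$ are $O_2(s^{-11/4})$, so $\lambda,\nu=O(s^{-9/4})$. By \eqref{Defw} and \eqref{DefM},
\[
\f M{rr'}=1+(1+\lambda)\f{4w}{(1-w)^2}-i\nu=e^E\Big(1-i\nu+\f{\mu w}{(1+w)^2}\Big),\qquad \mu=4(\lambda+i\nu).
\]
This gives \eqref{LogM} with $\zeta=\mu w+\zeta_1$. Here $\zeta_1$ is an analytic function of $(w,\lambda,\nu)$ that is bounded by
\[
C|w|^2(|\lambda|+|\nu|)+C(|\lambda|+|\nu|)^2.
\]
Hence $\zeta_1=O(s^{-9/2})$ and $\zeta_1=O_2(s^{-5})$. The $w$-derivative of this function is $O(s^{-15/4})$, and its other two first derivatives are $O(s^{-9/4})$. So $\zeta_1'=O_2(s^{-13/4})$. By \eqref{wEst},
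\[
(\mu w)'+i\omega'\mu w=\mu'w+\mu(w'+i\omega'w)=O_2(s^{-\f{13}4}).
\]
Finally, $\mu w$ is both $O(s^{-15/4})$ and $O_2(s^{-17/4})$. These bounds imply \eqref{ZetaEst}.
\end{proof}

The next lemma is the reason for the choices \eqref{Defw} and \eqref{Defr}.

\begin{lemma}\label{t:Crapper}
On $[1,\infty)$,
\[
\Im E'+k\sinh\Re E=4\Im(w'+i\omega'w)+O_2(s^{-\f{11}4}).
\]
\end{lemma}

\begin{proof}
Direct computation gives
\[
E'=\f{4w'}{1-w^2},\qquad \sinh\Re E=\f{4(1+w\bar w)\Re w}{(1-w^2)(1-\bar w^2)},\qquad \Re\f w{1-w^2}=\f{(1-w\bar w)\Re w}{(1-w^2)(1-\bar w^2)}.
\]
We obtain the identity that underlies Crapper's waves:
\begin{equation}\label{CrapperId}
\Im E'+k\sinh\Re E=4\Im\f{w'+i\tilde kw}{1-w^2},\qquad \tilde k=k\,\f{1+w\bar w}{1-w\bar w}.
\end{equation}
By \eqref{PsiThree}, $w\bar w=\f9{64}A\bar As^{-3}+O(s^{-13/4})$. Hence
\[
\tilde k=\omega'-\f\gamma s+\f{A\bar A}{8s}+O(s^{-\f54})=\omega'+O(s^{-\f54}).
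\]
Replacing $\tilde k$ by $\omega'$ in \eqref{CrapperId} costs $O(s^{-11/4})$. By \eqref{wEst}, dropping the denominator then costs $O_2(s^{-4})$.
\end{proof}

\begin{proposition}\label{t:Bounded}
The map $\cF$ is bounded from a small ball of $\R\times\cY\times\cZ$ into $\cY\times\cZ$. Moreover, on $\R$,
\begin{equation}\label{ThetaE}
\sigma'/\sigma=\Re E'+O_2(s^{-\f94}),\qquad \theta'=\Im E'+O_2(s^{-\f94}).
\end{equation}
\end{proposition}

\begin{proof}
On $[0,1]$, the functions $\sigma',\theta',q',N'$ and $E'$ are bounded in $L^2$, and hence so is $\cF_1$. Now let $s\ge1$. Lemma \ref{t:Potential} gives
\begin{equation}\label{ImMQ}
\f{\Im M}Q=\f3{2s^2}\Im\Psi'+O_2(s^{-\f{15}4}),
\end{equation}
with a constant $O(\|\bx\|)$. By \eqref{Outer} and Lemma \ref{t:LogM},
\begin{align*}
\theta'&=\Im E'+\Im\zeta'+\f3{2s^2}\Im\Psi'+O_2(s^{-\f{11}4}),\\
\tau&=\Re E+\Re\zeta-\f12\log\Big(1+\f{3\psi}{r^2}\Big).
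\end{align*}
These two formulas and \eqref{ZetaEst} yield \eqref{ThetaE}. Since $E=O(s^{-3/2})$, $\zeta=O(s^{-15/4})$ and $\psi=O(s^{-5/2})$, the second formula also gives
\[
k\sinh\tau=k\sinh\Re E+\omega'\Re\zeta-\tfrac23\psi+O(s^{-4}),\qquad \sigma\psi=\psi+O(s^{-4}).
\]
We insert these expansions in \eqref{FOuter}. The two terms containing $\zeta$ add up to $\Im(\zeta'+i\omega'\zeta)=O_2(s^{-3})$. Using Lemma \ref{t:Crapper}, and then \eqref{wEq} and \eqref{psiEst}, we get
\begin{align*}
\f3{2s}\cF_1&=4\Im(w'+i\omega'w)+\f3{2s^2}\Im\Psi'-\f13\psi+O_2(s^{-\f{11}4})\\
&=\f3{2s}\Im(\Psi''+i\omega'\Psi')-\f13\Re\Psi+O_2(s^{-\f{11}4})
=\f3{2s}\Im L\Psi+O_2(s^{-\f{11}4}).
\end{align*}
As $\Im L\Psi=g$, the function $\cF_1$ is bounded in $\cY$.

By \eqref{Holo},
\[
\cF_2=\ell-\big(\sigma'/\sigma-\Re E'\big)+\cR_\ell\Im E+G_\ell(\theta-\Im E).
\]
The second term is bounded in $\cY$ by \eqref{ThetaE}. The third is bounded in $\cY$ by \eqref{wEst} and Proposition \ref{t:DN}$(i)$. The last is bounded in $\cZ$ by \eqref{ThetaE} and Proposition \ref{t:DN}$(iii)$.
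\end{proof}

\subsection{Solution of the reduced equation}
By \eqref{ThetaE}, the angle at infinity
\begin{equation}\label{DefEps}
\e(\bx)=\lim_{s\to\infty}\theta(s)=\int_0^\infty(\theta'-\Im E')\,ds
\end{equation}
is well defined.

\begin{proposition}\label{t:IFT}
Near the origin of $\R\times\cY\times\cZ$, the zero set of $\cF$ is a real analytic curve $m\mapsto(m,g(m),\ell(m))$. Along this curve $g=O(m^2)$, and $\e=m+O(m^2)$ is a real analytic function of $m$.
\end{proposition}

\begin{proof}
\emph{Step 1: analyticity.} We complexify the three spaces. Extend $\Psi,\bar\Psi,A,\bar A$ complex-linearly in $(m,g)$, as four separate objects. The bar of a formula now means the same formula with $i,h,\Psi,A$ exchanged with $-i,\bar h,\bar\Psi,\bar A$. The symbols $\Re$ and $\Im$ are defined from this bar in the usual way.

The bounds of Proposition \ref{t:Linear} and their barred versions persist by linearity. So do the relation $\bar\Psi(s)=\Psi(-s)$ and the location of the spectrum. Proposition \ref{t:DN} allows complex $\ell$. The arguments above used only these facts and algebraic identities. Thus $\cF$ and $\e$ are defined and bounded on a complex ball.

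Pairing with a test function $\varphi$, the quantities $\int\varphi\,\cR_\ell u$ and $\int\varphi\,G_\ell u$ are holomorphic in $\ell$. Indeed, by Appendix \ref{s:DN}, their $\ell$-dependent parts are uniformly convergent integrals of holomorphic kernels. Test functions form a norming family of functionals on all our spaces, and a bounded map that is holomorphic when tested against a norming family is holomorphic. Applying this principle in turn to $\psi$, to $f$, to $(\sigma,\theta)$ and to $\cF$, we conclude that $\cF$ and $\e$ are holomorphic.

\emph{Step 2: the derivative at the origin.} If $m=g=0$, then $\psi=\theta=0$ and $\sigma=1$. So $\cF(0,0,\ell)=(0,\ell)$. Now take $\ell=0$ and expand to first order in $(m,g)$. Then $f=0$, $r=s$, $F=\Psi'$ and $\psi=\Re\Psi$. On $[1,\infty)$ we find
\[
\theta'=\f3{2s}\Im\Psi'',\qquad \tau=\f{3\psi'}{2s}-\f{3\psi}{2s^2}.
\]
On $[0,1]$ we find
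\[
\theta'=\tfrac13\psi-\tfrac23s\psi',\qquad q'=-s\theta',\qquad N=-\Im\Psi'.
\]
In both regions, to first order,
\[
\cF_1=\Im\Psi''+\tfrac49s^2\psi'-\tfrac29s\psi=\Im L\Psi=g.
\]
Hence $D_{(g,\ell)}\cF(0)$ is triangular with the identity on the diagonal, and $\p_m\cF_1(0)=0$. The analytic implicit function theorem gives the curve, with $g=O(m^2)$.

\emph{Step 3: the angle.} Let $\psi_0=\Re\Psi_0$. Since $\Im L\Psi_0=0$, Step 2 shows that along the curve $\p_m\theta'|_{m=0}=\f13\psi_0-\f23s\psi_0'$ on all of $[0,\infty)$. Integrating by parts and using \eqref{PsiZero},
\[
\f{d\e}{dm}\Big|_{m=0}=\int_0^\infty\psi_0\,ds=\f12\widehat{\psi_0}(0)=1.\qedhere
\]
\end{proof}

\section{Proof of the main results}\label{s:Proof}

By Proposition \ref{t:IFT}, we may use $\e$ as an analytic parameter on the curve, and $\|\bx\|\lesssim|\e|$. Fix a small real $\e$, and put $Z=(p+iq)e^{i\theta}$. By Lemma \ref{t:Reduction}, $Z'=\sigma e^{i\theta}$. Both $\sigma-1$ and $\theta$ are $O(|\e|)$ in $L^\infty(\R)$, since they are bounded holomorphic functions of $\bx$ that vanish at the origin. So $\Sigma=Z(\R)$ is the graph of an even function $\eta_*$. Let $\Omega$ be the region below it.

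\subsection{Existence}
\begin{proof}[Proof of Theorem \ref{t:Exist}]
\emph{Step 1: the conformal map.} Let $\Lambda$ be holomorphic in $\C_-$, with imaginary part the Poisson integral of $\theta\circ\al^{-1}$. This boundary function is locally $C^{1/2}$, so $\Lambda$ is continuous up to $\R$. By \eqref{GlH} and \eqref{Conf}, we can choose the additive constant so that $\Lambda\circ\al=\log(\sigma/\al')+i\theta$. Hence a primitive $\mathbf Z$ of $e^\Lambda$ satisfies $\mathbf Z\circ\al=Z$.

Since $|\arg\mathbf Z'|\lesssim|\e|$, all difference quotients of $\mathbf Z$ have positive real part. Thus $\mathbf Z$ is injective on $\overline{\C_-}$. For the same reason, horizontal segments have nearly horizontal images and vertical segments have nearly vertical images. Therefore
\[
|\mathbf Z(x-iy)-\mathbf Z(0)|\gtrsim|\mathbf Z(x)-\mathbf Z(0)|+\int_0^y\Re\mathbf Z'(x-it)\,dt,\qquad y\ge0.
\]
The first term tends to infinity with $|x|$. For bounded $x$ and $t\ge1$, Harnack's inequality gives $\Re\mathbf Z'(x-it)\gtrsim1/t$. So $\mathbf Z$ is proper, and $\mathbf Z(\C_-)$ is a component of $\C\setminus\Sigma$. By orientation it is $\Omega$.

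\emph{Step 2: the potential.} Let $\Phi$ be the function in the Hardy space $H^2(\C_-)$ whose real part on $\R$ is $\psi\circ\al^{-1}$. Set $\phi_*=\Re\Phi\circ\mathbf Z^{-1}$. This function is harmonic, even in $x$, and bounded by $\|\psi\|_{L^\infty}$. By \eqref{GlH}, $(\Phi\circ\al)'=\psi'-iN$, which is locally $C^{1/2}$. So $\phi_*\in C^1(\overline\Omega)$, and the Cauchy--Riemann equations give $N=\sigma\p_n\phi_*$. Now \eqref{Kin} and \eqref{Dyn} show that \eqref{Profile} holds.

For smoothness, we write \eqref{Kin} and \eqref{Dyn} in the parameter $\al$. Suppose that $\theta\in C^{j+1/2}_{loc}$, which is true for $j=0$. By the local form of Privalov's theorem, $\mathbf Z'\in C^{j+1/2}_{loc}$. Equation \eqref{Kin} reads $\Im\Phi'=\f23\Im(\overline{\mathbf Z}\mathbf Z')$, so $\Phi'\in C^{j+1/2}_{loc}$ as well. Then \eqref{Dyn} gives $\theta\in C^{j+3/2}_{loc}$. By induction, $\eta_*$ and $\phi_*$ are smooth.

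\emph{Step 3: bounds for the velocity.} Cut $\psi$ smoothly into pieces supported where $\la s\ra\approx R$, with $R$ dyadic. On each piece $\al'$ is comparable to a constant. After composition with $\al^{-1}$, a piece $\psi_R$ therefore satisfies
\[
\|\psi_R\|_{\dot H^{1/2}}^2\lesssim\|\psi_R\|_{L^2}\|\psi_R'\|_{L^2}\lesssim\e^2R^{-2}.
\]
Summing, and using the conformal invariance of the Dirichlet integral, we get $\|\nabla\phi_*\|_{L^2}\lesssim|\e|$.

Next, $\psi'-iN=O(|\e|s^{-1/2})$, so $\Phi'$ lies in the Hardy space $H^4(\C_-)$. The functions $1/\mathbf Z'$ and $(\mathbf Z-i)^{1/2}$ do not vanish and have bounded arguments, so they belong to the Smirnov class. Hence so does $(\mathbf Z-i)^{1/2}\Phi'/\mathbf Z'$. Its boundary values are $O(|\e|)$. A function in the Smirnov class is bounded by the supremum of its boundary values \cite[Theorem 2.11]{Du}. This proves \eqref{PhiBound}.

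\emph{Step 4: bounds for the surface.} For $s\ge1$ we have $|Z|^2=Q$ and $\bar ZZ'=M$. Thus $\theta=\arg Z+\arg M$ and $(\arg Z)'=\Im M/Q$. Lemma \ref{t:Potential} and \eqref{DefM} give
\[
\arg M=\f3{2s}\Im\Psi'+O(|\e|s^{-\f94}).
\]
In particular $\arg Z\to\e$. We integrate \eqref{ImMQ} from $s$ to infinity, integrating the first term by parts and using $\Psi=O(|\e|s^{-1})$. The result is
\begin{equation}\label{Args}
\arg Z=\e+O(|\e|s^{-\f{11}4}),\qquad \theta=\e+\f3{2s}\Im\Psi'+O(|\e|s^{-\f94}).
\end{equation}
At $x=\Re Z\approx s$ we have $\eta_*-\eta_0=|Z|\sin(\arg Z-\e)/\cos\e$ and $\eta_*'=\tan\theta$. On $[0,1]$, both $q$ and $\theta$ are $O(|\e|)$. This proves \eqref{EtaBound}, and \eqref{Attain} follows by scaling.

\emph{Step 5: the energy.} By scaling it suffices to take $t=1$. Multiply the last equation of \eqref{Profile} by $q=X\cdot n=\f32\p_n\phi_*$:
\[
\kappa q=\tfrac12\phi_*\p_n\phi_*+\big(\tfrac12|\nabla\phi_*|^2X-(X\cdot\nabla\phi_*)\nabla\phi_*\big)\cdot n.
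\]
The vector field in parentheses is divergence free. Since $\nabla\phi_*\in L^2$, there are radii $R\to\infty$ along which $R\int_{\Omega\cap\p B_R}|\nabla\phi_*|^2\to0$. As $\phi_*$ is bounded, the integral of the right-hand side over $\Sigma\cap B_R$ tends to $\f12\int_\Omega|\nabla\phi_*|^2$ along these radii. By \eqref{Frame}, the integral of the left-hand side is $2R-\operatorname{length}(\Sigma\cap B_R)+o(1)$. The quantity $2R-\operatorname{length}(\Sigma\cap B_R)$ is monotone for large $R$, so \eqref{Energy} follows.
\end{proof}

\subsection{Asymptotics}
\begin{proof}[Proof of Theorem \ref{t:Asymp}]
By Proposition \ref{t:IFT}, $A$ is analytic in $\e$ and $A=A_0\e+O(\e^2)$. We can thus write $A=-\f23ae^{ib}$ with $a$ and $b$ as in the theorem. Then $\gamma=a^2/18$.

Since $\rho^2=r^2+3\psi$, we have $\rho^3=r^3+O(s^{-3/2})$ and $\rho=s+O(s^{-1})$. So \eqref{Defr} gives
\[
\omega(s)=\f4{27}r^3+\gamma\log s=\f4{27}\rho^3+\f{a^2}{18}\log\rho+O(\rho^{-\f32}).
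\]
The formula for $\theta$ now follows from \eqref{Args} and \eqref{PsiThree}. We also have $p=s+O(s^{-1})$, $q=O(|\e|s^{-1/2})$ and $v=\Re\Psi'+O(|\e|s^{-2})$. Thus \eqref{Dyn} gives $\kappa=-\f23s\Re\Psi'+O(|\e|s^{-1})$, and the formula for $\kappa$ follows in the same way.

At the tip, $\eta_*(0)=q(0)=3N(0)/(2\sigma(0))$ and $\eta_*''(0)=\f13\psi(0)-\f29q(0)^2$. Both are analytic in $\e$. By \eqref{PsiZero}, their derivatives at $\e=0$ are
\[
\f3\pi\int_0^\infty\f{\sin\xi^{3/2}}{\xi^{1/2}}\,d\xi=\f{\Gamma(1/3)}\pi,\qquad \f2{3\pi}\int_0^\infty\f{\sin\xi^{3/2}}{\xi^{3/2}}\,d\xi=\f{2\Gamma(2/3)}{3\pi}.\qedhere
\]
\end{proof}

\appendix

\section{Estimates for the linear profile equation}\label{s:Linear}

We call a function $u$ symmetric if $u(-s)=\overline{u(s)}$. The operator $L$ preserves this property.

\begin{lemma}\label{t:ODE}
Let $S=O_2(s^{-7/4})$ be symmetric. Then $Lu=S$ has a unique symmetric solution that tends to zero at infinity. It satisfies $u=O(s^{-5/2})$ and $u'=O(s^{-1/2})$. For $s\ge1$,
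\[
u'=As^{-\f12}e^{-i\omega}+O(s^{-\f34}),
\]
where $A$ is a bounded $\R$-linear function of $S$.
\end{lemma}

\begin{proof}
In the variable $z=-i\omega(s)$, the equation $Lu=0$ becomes Kummer's equation
\[
zu_{zz}+(\tfrac23-z)u_z+\tfrac16u=0.
\]
We use the classical asymptotics of its solutions \cite[Sections 13.2 and 13.7]{DLMF}. On $[1,\infty)$ there is a basis
\[
Y_1=s^{\f12}\big(1+O(s^{-3})\big),\qquad Y_2=s^{-\f52}e^{-i\omega}\big(1+O(s^{-3})\big),
\]
and these expansions can be differentiated. The Wronskian is $W=-\f49ie^{-i\omega}$.

The symmetric solutions of $Lu=0$ are the real linear combinations of
\[
u_1={}_1F_1(-\tfrac16;\tfrac23;-i\omega),\qquad u_2=is\,{}_1F_1(\tfrac16;\tfrac43;-i\omega).
\]
As $z\to-i\infty$, the nonoscillating part of ${}_1F_1(\mathsf a;\mathsf b;z)$ is asymptotic to $\Gamma(\mathsf b)(-z)^{-\mathsf a}/\Gamma(\mathsf b-\mathsf a)$. So the coefficients of $Y_1$ in $u_1$ and $u_2$ are positive multiples of $e^{i\pi/12}$ and $e^{5i\pi/12}$. These two numbers are linearly independent over $\R$, which proves uniqueness.

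For existence, put
\[
u_p=Y_1\int_s^\infty\f{Y_2S}W-Y_2\int_s^\infty\f{Y_1S}W,\qquad s\ge1.
\]
The two integrals are $O(s^{-13/4})$ and $O(s^{-1/4})$. Thus $Lu_p=S$, $u_p=O(s^{-11/4})$ and $u_p'=O(s^{-3/4})$. The solution of $Lu=S$ with zero Cauchy data at $s=0$ is symmetric. On $[1,\infty)$ it equals $u_p+c_1Y_1+c_2Y_2$ with bounded $c_1,c_2$. Adding a real combination of $u_1$ and $u_2$ removes the term in $Y_1$, and the stated bounds follow.
\end{proof}

\begin{proof}[Proof of Proposition \ref{t:Linear}]
Let $g\in\cY$ with $\|g\|_{7/4}\le1$. Since $g$ is odd,
\[
Hg(s)=\f2\pi\,\mathrm{p.v.}\!\int_0^\infty\f{y\,g(y)}{s^2-y^2}\,dy.
\]
For $R\le\la s\ra\le2R$, the region $R/4\le\la y\ra\le8R$ is handled by the $L^2$ bound for $H$. The rest is at most
\[
CR^{-2}\int_0^Ry|g|\,dy+C\int_R^\infty y^{-1}|g|\,dy\lesssim R^{-\f74}.
\]
So $S=Hg+ig$ is $O_2(s^{-7/4})$. It is symmetric and has spectrum in $(-\infty,0]$. Let $u$ be the solution given by Lemma \ref{t:ODE}.

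For every tempered distribution $u$,
\begin{equation}\label{LHat}
\widehat{Lu}=\tfrac49(\xi\hat u)''+\tfrac29\hat u'-\xi^2\hat u.
\end{equation}
On $\xi>0$, the kernel of this differential operator is spanned by $\xi^{-3/2}\exp(\pm\xi^{3/2})$. It contains no nonzero bounded function. Our $u$ belongs to $L^1$, so $\hat u=0$ on $\xi>0$.

Next, let $\Psi_0$ be as in \eqref{PsiZero}. It is symmetric and tends to zero at infinity. Its Fourier transform is $4|\xi|^{-3/2}\sin|\xi|^{3/2}$ for $\xi<0$, and zero for $\xi>0$. This function is annihilated by \eqref{LHat} away from $\xi=0$, and its jump at the origin produces $-\f83\delta_0$. Hence $L\Psi_0=-\f4{3\pi}$.

Since $Lh=-\f23i+O(s^{-3})$, Lemma \ref{t:ODE} applies to $\Psi_0+\f{2i}\pi h$. We set $\Psi=m\Psi_0+u$. Then $\Im L\Psi=g$, and $\Psi+\f{2im}\pi h$ satisfies the bounds of Lemma \ref{t:ODE}. This gives \eqref{PsiOne} and \eqref{PsiThree}. The identity $\Psi''+i\omega'\Psi'=L\Psi+\f29is\Psi$ gives \eqref{PsiTwo}.

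Finally, the phase $\xi^{3/2}-s\xi$ in \eqref{PsiZero} is stationary at $\xi=\f49s^2$, with value $-\omega(s)$ and second derivative $9/(8s)$. By the method of stationary phase, the leading oscillating term of $\Psi_0$ is
\[
\f{9}{2i\sqrt\pi}\,e^{i\pi/4}s^{-\f52}e^{-i\omega}.
\]
Multiplying by $-i\omega'$ gives the value of $A_0$.
\end{proof}

\section{Results on the Dirichlet--Neumann operator}\label{s:DN}

\begin{proof}[Proof of Proposition \ref{t:DN}]
Write $\ell=\ell_0+\ell_1$ with $\ell_0=cs/(1+s^2)$, so that $\al'=\la s\ra^c\exp\int_0^s\ell_1$. Put $s_t=s+t(y-s)$ and
\[
P(s,y)=\f{\al(s)-\al(y)}{(s-y)\al'(s)}=\int_0^1\f{\al'(s_t)}{\al'(s)}\,dt.
\]
Then $\cR_\ell u=\f1\pi\int K(s,y)u'(y)\,dy$, where
\begin{equation}\label{Kernel}
K=\f{P^{-1}-1}{s-y},\qquad \p_yK=\f1{(s-y)^2}\Big(\f{\al'(y)}{\al'(s)P^2}-1\Big).
\end{equation}
If $|y|\le|s|$, then $|\al'(s_t)/\al'(s)-1|\lesssim\|\ell\|_\cZ(\la s\ra/\la s_t\ra)^{1/2}$, and the last factor has bounded mean in $t$. So $P=1+O(\|\ell\|_\cZ)$ in this case. With $\delta=1/100$ and $B=\la s\ra+\la y\ra$, it follows for small $\ell$ and all $s,y$ that
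\begin{equation}\label{Chord}
|\al(s)-\al(y)|\gtrsim|s-y|B^{-\delta},\qquad |\al'(s)|+|\al'(y)|\lesssim B^\delta.
\end{equation}

Fix $R\ge1$ and let $s\in I=\{s\ge0:R\le\la s\ra\le2R\}$. Negative $s$ are treated in the same way. We must prove $L^2(I)$ bounds of size $R^{-5/4}$. Let $J$ be the $R/4$-neighborhood of $I$. Let $\chi$ be a cutoff at scale $R$, supported in $J$ and equal to one on the $R/8$-neighborhood of $I$.

\emph{Step 1: the far part in $(i)$ and $(ii)$.} For $y\in\operatorname{supp}(1-\chi)$ we have $|s-y|\gtrsim B$. By \eqref{Chord},
\[
|K|\lesssim B^{-1+2\delta},\qquad |\p_yK|+|\p_s\p_yK|\lesssim(1+|\ell(s)|)B^{-2+4\delta}.
\]
We integrate by parts in $y$ and use $u\in L^1$. Then $\cR_\ell((1-\chi)u)$ and its derivative are $O((1+|\ell(s)|)R^{-2+4\delta})$ on $I$, which suffices.

\emph{Step 2: the near part in $(i)$.} Let $\cM\ell$ and $\cM\ell_1$ be the Hardy--Littlewood maximal functions of the restrictions of $\ell$ and $\ell_1$ to $J$. Their $L^2$ norms are $O(R^{-1/2})$ and $O(R^{-5/4})$. Since $\|\ell\|_{L^1(J)}$ is small, \eqref{Kernel} gives
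\begin{equation}\label{KNear}
|K|+|s-y||\p_yK|\lesssim\cM\ell(s),\qquad y\in J.
\end{equation}
Let $\varrho=(2R)^{-8}$. For $V\in H^1$ supported in $J$, we integrate by parts only where $|s-y|\ge\varrho$, and get
\begin{equation}\label{NearEst}
\Big|\int KV'\,dy\Big|\lesssim\cM\ell(s)\Big(\varrho^{\f12}\|V'\|_{L^2}+\log(2R)\|V\|_{L^\infty}\Big).
\end{equation}
For $V=\chi u$, the right-hand side is $O(R^{-2}\log(2R))$ in $L^2(I)$. This proves $(i)$.

\emph{Step 3: the near part in $(ii)$.} By mollifying $\ell_1$ and passing to the limit in distributions, we may assume that $\ell$ is smooth. A superscript $0$ will denote the objects associated with $\ell_0$. On $J\times J$ we have $|\p_s\p_yK^0|\lesssim R^{-3}$. So $K^0$ contributes $O(R^{-7/2})$ to $(\cR_\ell(\chi u))'$, which is acceptable.

Let $K^1=K-K^0$ and $V=(\chi u)'$. Then $\|V\|_{L^\infty}\lesssim R^{-1/2}$ and $\|V'\|_{L^2}\lesssim R^2$. We have
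\[
\p_s\int K^1V\,dy=\int K^1V'\,dy+\int(\p_s+\p_y)K^1\,V\,dy.
\]
By \eqref{Kernel}, $K^1$ satisfies \eqref{KNear}, and hence \eqref{NearEst}, with $\cM\ell_1$ in place of $\cM\ell$. So the first integral is $O(\cM\ell_1(s))$.

For the second integral, we compute
\[
(\p_s+\p_y)K=\f1{s-y}\int_0^1\big(\ell(s)-\ell(s_t)\big)\Xi_t\,dt,\qquad \Xi_t=\f{\al'(s_t)}{\al'(s)P^2}.
\]
On $J$ we have
\[
|\Xi_t-1|\lesssim(|s-y|/R)^{\f12},\qquad |\Xi_t-\Xi_t^0|\lesssim|s-y|\cM\ell_1(s),\qquad |\ell_0|\lesssim R^{-1}.
\]
Hence
\[
(\p_s+\p_y)K^1=\f1{s-y}\int_0^1\big(\ell_1(s)-\ell_1(s_t)\big)\,dt+O\Big(\f{\cM\ell_1(s)}{(R|s-y|)^{1/2}}\Big).
\]
The error term contributes $O(\cM\ell_1(s)\|V\|_{L^\infty})$. On $|s-y|\ge\varrho$, the main term contributes at most $\log(2R)$ times this amount. On $|s-y|\le\varrho$ we replace $V(y)$ by $V(s)$, at the cost $O(\cM\ell_1(s)\varrho^{1/2}\|V'\|_{L^2})$. All three bounds are $O(\cM\ell_1(s))$. What remains is
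\[
-V(s)\int_0^1\Big(\mathrm{p.v.}\!\int_{|z|\le t\varrho}\f{\ell_1(s-z)}z\,dz\Big)dt.
\]
Truncated Hilbert transforms are uniformly bounded on $L^2$. So this term is $O(R^{-7/4})$ in $L^2(I)$, and $(ii)$ follows.

\emph{Step 4: proof of $(iii)$.} In \eqref{Gl} we split $u'=\chi u'+(1-\chi)u'$. By \eqref{KNear} and the $L^2$ bound for $H$, the first part contributes $O(R^{-3/2})$ in $L^2(I)$. For $R\le2$ the second part contributes $O(1)$. For $R\ge2$ and $y\in\operatorname{supp}(1-\chi)$, \eqref{Chord} gives
\[
\f{\al'(s)}{\al(s)-\al(y)}-\f{\al'(s)}{\al(s)}=\f{\al'(s)}{\al(s)}\cdot\f{\al(y)}{\al(s)-\al(y)}=O\big(R^{-1}\la y\ra B^{-1+2\delta}\big).
\]
The integral of this expression against $|u'|$ is $O(R^{-7/4})$. Also $\int|\chi u'|\lesssim R^{-1}$. Therefore, for $s\ge1$,
\[
G_\ell u=\f{\al'}{\pi\al}\int_\R u'\,dy+O_2(s^{-\f74}).
\]
Finally, $\al'=C_\infty s^c(1+O(s^{-3/4}))$ for a constant $C_\infty$ close to $1$. Hence $\al'/\al=(1+c)/s+O(s^{-7/4})$. Since $G_\ell u$ is odd, $(iii)$ follows.
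\end{proof}

\end{document}
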